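\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ThreeSUM}{\textsf{3SUM}}
\newcommand{\CountSUM}{\textsf{\#3SUM}}
\newcommand{\SUM}{\textsf{SUM}}
\newcommand{\LDT}{\textsf{LDT}}
\newcommand{\CountIP}{\textsf{\#InnerProduct}}
\newcommand{\ModCount}{\textsf{ModCount}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\AR}{\tilde{R}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\Patrascu}{P\v{a}tra\c{s}cu}
\setlist[description]{leftmargin=1.5cm,labelindent=\parindent}

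\title{Even Sums, Small Universes, and Asymptotic Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-\SUM{} problem asks whether one can pick an entry from each of $k$ lists of $n$ numbers so that the total is zero. Meet-in-the-middle solves it in $\Ot(n^{\ceil{k/2}})$ time. This bound was recently beaten by a polynomial factor for every odd $k$, but the conjecture that the exponent $k/2$ is optimal for even $k$ has survived.

We prove that this conjecture and the asymptotic rank conjecture, in its form for general tensors, cannot both be true. The proof has two parts. The first is a reduction to a small universe. The fast Fourier transform counts the \ThreeSUM{} solutions among $n$ integers of magnitude $n^{3/2}$ in $\Ot(n^{3/2})$ time. We show that \emph{any} polynomial improvement on this bound solves $k$-\SUM, and $k$-variate linear degeneracy testing over the reals, in $O(n^{(1/2-\delta)k})$ time for some $\delta>0$ and all large $k$. The second part derives such an improvement from a bound on the asymptotic rank of one fixed tensor.

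Our reduction also shows that the $k$-\SUM{} conjecture implies a quadratic lower bound for counting pairs of vectors with a given inner product. Finally, we give an unconditional algorithm for every odd $k\ge5$ that runs in $O(n^{(k+1)/2-\epsilon_0})$ time, where $\epsilon_0>0$ does not depend on $k$. It handles real inputs for all large odd $k$.
\end{abstract}

\section{Introduction}

For three decades the hardness of \ThreeSUM{} served as an explanation for quadratic running times~\cite{GO95,Pat10}. Gr\o nlund and Pettie~\cite{GP18} gave the first sign that the explanation was unsound, and truly subquadratic algorithms are now known~\cite{AVW26,CIMY26}. It is natural to ask how much of the surrounding theory will follow \ThreeSUM{} down, and what the remainder rests on.

This paper is about the part that is still standing, namely $k$-\SUM{} for even $k$. We shall be concerned with the following problems.

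\begin{description}
\item[$k$-\SUM:] Given lists $A_1,\ldots,A_k$, each of at most $n$ integers of magnitude $n^{O(1)}$, decide whether $a_1+\cdots+a_k=0$ for some $a_i\in A_i$.
\item[$k$-\LDT:] For fixed reals $\alpha_0,\ldots,\alpha_k$ and a given set $A$ of $n$ reals, decide whether $\alpha_0+\sum_i\alpha_ia_i=0$ for some $a_1,\ldots,a_k\in A$.
\item[\CountSUM:] Given $A,B,C\subseteq\{0,\ldots,U-1\}$, count the triples in $A\times B\times C$ with $a+b=c$.
\item[\CountIP:] Given two lists of at most $n$ vectors in $\{0,1\}^D$ and an integer $z$, count the pairs, one vector from each list, whose inner product is $z$.
\end{description}

\subsection{What Remains of the $k$-\SUM{} Conjecture}

The meet-in-the-middle algorithm~\cite{HS74} splits the lists into two halves, enumerates the sums of each half, and sorts. The $k$-\SUM{} conjecture~\cite{AL13} asserted that its exponent $\ceil{k/2}$ cannot be improved. Alman and Vassilevska Williams~\cite{AVW26} reported an $O(n^{1.9992})$-time algorithm for $k=3$. Chan, Itakura, Ma, and Yu~\cite{CIMY26} then obtained $O(n^{\ceil{k/2}-\epsilon_k})$ time on integer inputs for each odd $k$, for some $\epsilon_k>0$. These bounds recover part of the loss from rounding $k/2$ up. We know of no algorithm, for any constant $k\ge3$, whose exponent is below $k/2$. Subset Sum has been solved faster than by meet-in-the-middle~\cite{OAI26}, but the standard reduction goes from Subset Sum to $k$-\SUM{} and yields nothing in the other direction.

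We work with a weak form of the surviving conjecture. It follows from the conjecture for even $k$, so theorems that assume it are correspondingly stronger.

\begin{description}
\item[The weak $k$-\SUM{} conjecture:] There is no $\delta>0$ such that $k$-\SUM{} has a randomized $O(n^{(1/2-\delta)k})$-time algorithm for all sufficiently large $k$.
\end{description}

\subsection{Algorithms, Conjectures, and Reductions}

Gr\o nlund and Pettie~\cite{GP18} proved that $k$-\LDT{} has decision trees of depth $O(n^{k/2}\sqrt{\log n})$ for odd $k$. They left open whether the $O(n^{(k+1)/2})$ running time could be improved, even by a polylogarithmic factor, for any odd $k\ge5$. Kane, Lovett, and Moran~\cite{KLM19} later brought the depth for $k$-\SUM{} down to $O(n\log^2n)$, so linear decision trees offer no evidence for the conjecture.

Gr\o nlund and Pettie also drew attention to the exponent $3/2$. \Patrascu's lower bounds~\cite{Pat10} for triangle enumeration and dynamic problems say nothing unless the exponent of \ThreeSUM{} exceeds $3/2$. The weak $k$-\SUM{} conjecture gives exactly $3/2$, as one sees by merging the $k$ lists into three lists of length $n^{k/3}$. That observation leaves a wide gap, because the best \ThreeSUM{} algorithms have exponents near $2$.

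Small universes are different. By an observation of Seidel (see~\cite{Eri99}), the fast Fourier transform solves \CountSUM{} in $\Ot(U)$ time, which is $\Ot(n^{3/2})$ for sets of size $n$ when $U=n^{3/2}$. However, hashing a general instance into such a universe creates about $n^{3/2}$ false solutions. A count is useful only if these can be subtracted, and finding them appears to be as hard as the original problem. Carmosino et al.~\cite{CGIMPS16} \emph{guess} them, which gives a co-nondeterministic $\Ot(n^{3/2})$ bound.

Our other point of departure is algebraic. The \emph{asymptotic rank} of a tensor $T\in\mathbb{C}^D\otimes\mathbb{C}^D\otimes\mathbb{C}^D$ is $\AR(T)=\lim_{e\to\infty}R(T^{\otimes e})^{1/e}$, where $R$ is tensor rank. The \emph{asymptotic rank conjecture} states that $\AR(T)\le D$. It implies that the exponent of matrix multiplication is $2$. Strassen~\cite{Str94} formulated it for tight tensors. Throughout this paper we mean the extension to all tensors; see~\cite[Problem 15.5]{BCS97} and~\cite{KM25}. Bj\"orklund and Kaski~\cite{BK24} and Pratt~\cite{Pra24} proved that Strassen's conjecture contradicts the set cover conjecture. Their arguments exploit the product structure of the subsets of a ground set. A list of arbitrary numbers has no such structure.

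\begin{table}
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l|l}
Problem & Source & Time & Assumption\\\hline
$k$-\SUM, $k$-\LDT & \cite{HS74} & $\Ot(n^{\ceil{k/2}})$ & none\\
$k$-\SUM, odd $k$ & \cite{CIMY26} & $n^{\ceil{k/2}-\epsilon_k}$ & none\\
$k$-\SUM, odd $k\ge5$ & \textbf{new} & $n^{\ceil{k/2}-\epsilon_0}$ & none\\
$k$-\LDT, large odd $k$ & \textbf{new} & $n^{\ceil{k/2}-\epsilon_0}$ & none\\\hline
\CountSUM & Seidel & $\Ot(U)$ & none\\
\CountSUM, sets of size $U^{2/3}$ & \textbf{new} & $U^{1-\epsilon}$ & asymptotic rank conjecture\\\hline
 & & & \CountSUM{} in time $U^{1-\epsilon}$,\\
$k$-\SUM, $k$-\LDT, all large $k$ & \textbf{new} & $n^{(1/2-\delta)k}$ & \emph{or} asymptotic rank conjecture,\\
 & & & \emph{or} \CountIP{} in time $n^{2-\epsilon}$\\\hline
\end{tabular}
\caption{\label{tab:results}Old and new bounds. The positive constants $\epsilon_0$, $\epsilon$, and $\delta$ are independent of $k$.}
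\end{table}

\subsection{New Results}

Our first theorem says that beating the fast Fourier transform is enough to beat meet-in-the-middle. Table~\ref{tab:results} places it and the other results next to prior work.\footnote{We use a RAM with $O(\log n)$-bit words. Real numbers may be added, subtracted, compared, and multiplied by the fixed coefficients $\alpha_i$. Our algorithms for $k$-\SUM{} and $k$-\LDT{} are randomized, err with probability $o(1)$, and meet their time bounds in expectation. Hidden constants may depend on $k$, and $\Ot(\cdot)$ hides polylogarithmic factors.}

\begin{theorem}\label{thm:fft}
Suppose that for some $\epsilon>0$, \CountSUM{} on sets of size at most $U^{2/3}$ can be solved in $O(U^{1-\epsilon})$ time. Then there is a $\delta>0$ such that $k$-\SUM{} and $k$-\LDT{} can be solved in $O(n^{(1/2-\delta)k})$ time for all sufficiently large $k$.
\end{theorem}

Thus the weak $k$-\SUM{} conjecture implies a \emph{tight} bound. Seidel's algorithm is optimal for counting, up to subpolynomial factors, whenever $n\le U\le n^{3/2}$. Our second theorem casts doubt on that conclusion.

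\begin{theorem}\label{thm:arc}
The asymptotic rank conjecture implies that for some $\epsilon>0$, \CountSUM{} on sets of size at most $U^{2/3}$ can be solved deterministically in $O(U^{1-\epsilon})$ time. Consequently, the asymptotic rank conjecture and the weak $k$-\SUM{} conjecture are not both true.
\end{theorem}

The proof needs far less than the full conjecture. It suffices that the asymptotic rank of one explicit tensor be smaller than its obvious rank bound by a large constant factor; see Remark~\ref{rem:weak}.

Quadratic lower bounds for problems on pairs of vectors are usually derived from the Strong Exponential Time Hypothesis, or from hypotheses about weighted cliques~\cite{ABDN18}. Our reduction derives one from $k$-\SUM.

\begin{theorem}\label{thm:ip}
Suppose that for some $\gamma,\epsilon>0$, \CountIP{} in dimension $D\le n^\gamma$ can be solved in $O(n^{2-\epsilon})$ time. Then the conclusion of Theorem~\ref{thm:fft} holds.
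\end{theorem}

For odd $k$ the same method works with the ordinary Fourier transform. It gives a saving that does not deteriorate with $k$, and it answers the question of Gr\o nlund and Pettie for all but finitely many $k$.

\begin{theorem}\label{thm:odd}
Let $\epsilon_0=10^{-9}$. For every odd $k\ge5$, $k$-\SUM{} can be solved in $O(n^{(k+1)/2-\epsilon_0})$ time. The same bound holds for $k$-\LDT{} for all sufficiently large odd $k$.
\end{theorem}

Theorems~\ref{thm:fft}--\ref{thm:ip} are implications. We do not refute the conjecture for any even $k$ unconditionally, and we obtain nothing for small even $k$ such as $4$. All of our savings in the exponent are tiny, and we have not tried to optimize them.

\subsection{An Overview}

We follow the count-and-subtract plan of Carmosino et al.~\cite{CGIMPS16}, but we arrange that the false solutions need not be guessed. Each number is mapped to a random vector. Expanding the squared length of a sum of vectors produces terms that involve one vector and terms that involve two. This device goes back to Behrend~\cite{Beh46}, and Abboud, Lewi, and Williams~\cite{ALW14} used it to reduce $k$-\SUM{} to clique detection. We enforce only the one-vector terms, which costs few calls to the counting algorithm. Any false solution that gets through must then contain two vectors with an unusually large inner product. Such pairs are polynomially rare. After enumerating them we are left with a polynomially smaller instance, on which meet-in-the-middle is fast enough to list the false solutions.

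To count quickly we write the Fourier matrix as a sparse matrix plus a matrix of low rank, as in the work of Alman and Williams~\cite{AW17} and Dvir and Liu~\cite{DL20}. The sparse part keeps a sparse input sparse. The low-rank part moves the input into a small subspace that has a product structure and does not depend on the input. That is what allows a bound on asymptotic rank to be applied.

Section~\ref{sec:lemmas} collects known tools. Section~\ref{sec:filter} describes the random vectors, and Section~\ref{sec:reduction} uses them to prove Theorems~\ref{thm:fft} and~\ref{thm:ip}. Theorems~\ref{thm:arc} and~\ref{thm:odd} are proved in Sections~\ref{sec:arc} and~\ref{sec:odd}. Section~\ref{sec:conclusion} lists some open problems.

\section{Useful Lemmas}\label{sec:lemmas}

The first lemma lets us replace reals by integers. Fischer, Polak, and Schmidt~\cite{FPS26}, who used it to reduce real \ThreeSUM{} to integer \ThreeSUM, verified that it needs only additions and comparisons of reals.

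\begin{lemma}[Frank and Tardos~\cite{FT87}]\label{lem:FT}
Given $\alpha\in\mathbb{R}^d$, one can compute in $d^{O(1)}$ time a vector $v\in\Z^d$ with entries of magnitude $2^{O(d^3)}$ such that $\ip{\alpha}{x}$ and $\ip{v}{x}$ have the same sign for all $x\in\{-1,0,1\}^d$.
\end{lemma}

\begin{lemma}\label{lem:real}
There is an absolute constant $c_0$ such that $k$-\LDT{} reduces, in $O(n^{c_0})$ time and with error probability $o(1)$, to $k$ instances of $k$-\SUM.
\end{lemma}

\begin{proof}
Form the lists $\alpha_0+\alpha_1A,\ \alpha_2A,\ldots,\alpha_kA$ and apply Lemma~\ref{lem:FT} to their $kn$ entries. Reduce the resulting integers modulo a random prime $\pi\le n^{k+5}$. Each of the at most $n^k$ nonzero sums has $O(n^3)$ prime factors, so with probability $1-o(1)$ none of them is divisible by $\pi$. It remains to test whether some $k$ residues sum to $j\pi$, for $j=0,\ldots,k-1$.
\end{proof}

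A \emph{random modulus at scale $Q$} is a product $M=M_1M_2$ of independent, uniformly random primes $M_1\in[Q,2Q)$ and $M_2\in[2Q,4Q)$.

\begin{lemma}\label{lem:mod}
If $Q\ge n^{\Omega(1)}$, a fixed nonzero integer of magnitude $n^{O(1)}$ is divisible by a random modulus at scale $Q$ with probability $\Ot(1/Q^2)$.
\end{lemma}

\begin{proof}
The integer has $O(1)$ prime factors that are at least $Q$, and each of the two intervals contains $\Omega(Q/\log Q)$ primes.
\end{proof}

\begin{lemma}[Hoeffding~\cite{Hoe63}]\label{lem:hoeffding}
A sum of $m$ independent variables, each confined to an interval of length $\ell$, exceeds its mean by $s>0$ or more with probability at most $\exp(-2s^2/(m\ell^2))$.
\end{lemma}

Let $F_r=(e^{2\pi i a\xi/r})_{\xi,a\in\Z_r}$ be the Fourier matrix of order $r$. Dvir and Liu~\cite{DL20} proved that Fourier matrices are not rigid. We need only the following weak form of their theorem, for which Appendix~\ref{app:rigid} gives a short proof.

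\begin{lemma}\label{lem:rigid}
For every $\Lambda\ge1$ and $\gamma>0$ there is an integer $r\ge\Lambda$ and a decomposition $F_r=L+S$, with algebraic entries, such that $L$ has rank at most $r/\Lambda$ and each column of $S$ has at most $r^\gamma$ nonzero entries.
\end{lemma}

Finally, Yates's algorithm~\cite{Yat37} applies a Kronecker product of matrices to a vector one factor at a time. It has the following standard consequence.

\begin{lemma}\label{lem:yates}
Let $T$ be a fixed $D\times D\times D$ tensor with algebraic entries, and let $\rho\ge\max\{D,\AR(T)\}$. The trilinear form $T^{\otimes d}$ can be evaluated with $O((2\rho)^d)$ arithmetic operations, using constants from a fixed number field.
\end{lemma}

\begin{proof}
Fix $e$ with $R(T^{\otimes e})\le(1.5\rho)^e$. By the Nullstellensatz there is a decomposition of this size with algebraic entries. Pad $d$ to a multiple of $e$. Apply the $(d/e)$th Kronecker powers of the three matrices of the decomposition to the three arguments, multiply pointwise, and add. This takes $O(d(1.5\rho)^d)$ operations.
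\end{proof}

\section{A Filter with Conspicuous Mistakes}\label{sec:filter}

Partition the $k$ lists into $g\ge3$ \emph{groups}, some of which may be empty. Let $X_i$ be the set of ways to choose one entry from each list in group $i$, and for $x_i\in X_i$ let $\val(x_i)$ be the sum of the chosen entries. A \emph{tuple} is an element $x=(x_1,\ldots,x_g)$ of $X_1\times\cdots\times X_g$, and its value is $\val(x)=\sum_i\val(x_i)$. A \emph{solution} is a tuple of value zero.

The filter has two parameters, a dimension $m=O(\log n)$ and a rational constant $\beta\in(0,1)$. Put
\[
\sigma=\Bigl(\frac{\beta}{5g}\Bigr)^2,\qquad \mu=\exp(-8\sigma^2m),\qquad \mathcal{T}=\{t\in\Z^m \;:\; |t_j|<g/2\text{ for all }j\}.
\]
Note that $|\mathcal{T}|\le g^m$. Let $p=n^{O(1)}$ be an odd prime that exceeds $n$ and every $|\val(x)|$. Choose $\theta\in\Z_p^m$ uniformly. Independently, choose $s_1,\ldots,s_g\in\Z_p^m$ uniformly subject to $\sum_is_i=0$. For $x_i\in X_i$ define $v(x_i)$ to be the vector in $(-\frac12,\frac12)^m$ with
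\[
v(x_i)\equiv\frac{\val(x_i)\,\theta+s_i}{p}\pmod{\Z^m}.
\]
For $t\in\mathcal{T}$ let $f_t(v)=\|v\|^2-2\ip{v}{t}+\|t\|^2/g$. Any $g$ vectors satisfy
\begin{equation}\label{eq:square}
\Bigl\|\sum_iv_i-t\Bigr\|^2=\sum_if_t(v_i)+2\sum_{i<j}\ip{v_i}{v_j}.
\end{equation}
We use the following terminology.
\begin{itemize}
\item[---] The \emph{cap} $X_i^t$ consists of those $x_i\in X_i$ with $f_t(v(x_i))\le\sigma m$.
\item[---] The \emph{weight} $\wt(x)$ of a tuple is the number of $t\in\mathcal{T}$ with $x\in X_1^t\times\cdots\times X_g^t$.
\item[---] For $i\ne j$, the pair $(x_i,x_j)\in X_i\times X_j$ is \emph{close} if $\ip{v(x_i)}{v(x_j)}>\sigma m$.
\item[---] A tuple \emph{passes} if it has positive weight and contains no close pair.
\end{itemize}
Membership in a cap and closeness can be tested exactly in $\Ot(1)$ time, and a weight can be computed in $\Ot(|\mathcal{T}|)$ time.

\begin{lemma}\label{lem:filter}
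For all sufficiently large $n$ the following hold.
\begin{enumerate}
\item[(i)] Any fixed pair is close with probability at most $\mu$.
\item[(ii)] Any fixed solution passes with probability at least $1-g^2\exp(-\sigma^2m/(2g^2))$.
\item[(iii)] Any fixed tuple that is not a solution passes with probability at most $\beta^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $g\ge3$, the shifts $s_i$ and $s_j$ are independent and uniform. So $v(x_i)$ and $v(x_j)$ are independent, and their coordinates are independent with mean zero. Their inner product is a sum of $m$ independent variables of mean zero in $[-\frac14,\frac14]$. Apply Lemma~\ref{lem:hoeffding}.

(ii) Write $v_i=v(x_i)$. Since $\val(x)=0$, the vectors $\val(x_i)\theta+s_i$ are distributed uniformly subject to having sum zero. Hence $t=\sum_iv_i$ is an integer vector, and it lies in $\mathcal{T}$. Moreover, the $m$ coordinates of $(v_1,\ldots,v_g)$ are independent, and the distribution in each coordinate is invariant under permutations of the $g$ groups.

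Identity~\eqref{eq:square} holds coordinate by coordinate, and for this $t$ its left side is zero. Take expectations in one coordinate. The cross terms have mean zero, as in part (i). The contributions to $f_t(v_1),\ldots,f_t(v_g)$ have equal means, by symmetry, so these means are zero too. Each contribution lies in $[-g/2,g]$. By Lemma~\ref{lem:hoeffding}, $f_t(v_i)>\sigma m$ with probability at most $\exp(-\sigma^2m/(2g^2))$. This bound is at least $\mu$. A union bound over the $g$ caps and the $\binom g2$ pairs proves (ii).

(iii) If $x$ passes then, by~\eqref{eq:square}, some $t\in\mathcal{T}$ satisfies
\[
\Bigl\|\sum_iv(x_i)-t\Bigr\|^2\le g\sigma m+g(g-1)\sigma m=g^2\sigma m.
\]
On the other hand $\sum_iv(x_i)\equiv\val(x)\theta/p\pmod{\Z^m}$, and $\val(x)\theta$ is uniform in $\Z_p^m$ because $0<|\val(x)|<p$. Let $u_j$ be the distance from the $j$th coordinate of $\sum_iv(x_i)$ to the nearest integer. The $u_j$ are independent. For $\lambda=1/(g^2\sigma)$ we have
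\[
\E\bigl[e^{-\lambda u_j^2}\bigr]=\frac1p\sum_{|a|<p/2}e^{-\lambda a^2/p^2}\le\frac1p+\sqrt{\frac{\pi}{\lambda}}=\frac1p+\frac{\sqrt\pi}{5}\,\beta.
\]
By Markov's inequality,
\[
\Pr\Bigl[\sum_ju_j^2\le g^2\sigma m\Bigr]\le\Bigl(\frac ep+\frac{e\sqrt\pi}{5}\,\beta\Bigr)^m.
\]
Since $e\sqrt\pi<5$, this is at most $\beta^m$ once $p$ is large.
\end{proof}

The order in which the parameters can be chosen is important. Decreasing $\beta$ strengthens the filter without enlarging $\mathcal{T}$. It also makes close pairs more common, but they stay polynomially rare as long as $\beta$ is constant and $m=\Omega(\log n)$.

Now let $M$ be a random modulus at scale $Q\ge n^{\Omega(1)}$, independent of the filter. Call a tuple a \emph{stray} if its value is divisible by $M$ and it contains a close pair.

\begin{lemma}\label{lem:stray}
Let $y\le k$ be an integer such that any two groups together contain at most $y$ lists. In expected time
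\[
\Ot\Bigl(\max_{i<j}|X_i||X_j|+\mu n^y+n^{k-y}+n^k/Q^2\Bigr)
\]
one can either find a solution or list every stray exactly once. The expected number of tuples listed is $\Ot(1+n^k/Q^2)$.
\end{lemma}

\begin{proof}
For each $i<j$, find the close pairs in $X_i\times X_j$ by exhaustive search. Choose $y$ lists that include groups $i$ and $j$. Extend each close pair in all possible ways to these $y$ lists. By Lemma~\ref{lem:filter}(i), the expected number of extensions is at most $\mu n^y$. Enumerate all choices from the other $k-y$ lists, and sort both collections by value modulo $M$. We can now generate the strays in which $(x_i,x_j)$ is close, in $\Ot(1)$ time each.

Halt as soon as a solution is generated. Report any other tuple only if $(i,j)$ indexes its lexicographically first close pair. Every tuple generated before halting has a nonzero value divisible by $M$, and is generated $O(1)$ times. By Lemma~\ref{lem:mod} the expected number of such tuples is $\Ot(n^k/Q^2)$.
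\end{proof}

\section{From Counting to $k$-\SUM}\label{sec:reduction}

Theorems~\ref{thm:fft} and~\ref{thm:ip} both go through the following problem.

\begin{description}
\item[$\ModCount_g$:] Given $M=M_1M_2$, where $M_1<M_2<4M_1$ are primes, and $g$ lists of at most $M^{2/g}$ residues modulo $M$, count the ways to pick an entry from each list so that the sum is $0$ modulo $M$. The lists may contain repetitions.
\end{description}

Both meet-in-the-middle, for even $g$, and the Fourier transform solve this problem in $\Ot(M)$ time. We allow the hypothetical algorithms below to be randomized, since their error can be made negligible by taking the median of $O(\log n)$ runs.

\begin{proposition}\label{prop:main}
Suppose that for some $g\ge6$ and $\epsilon\in(0,1]$, $\ModCount_g$ can be solved in $O(M^{1-\epsilon})$ time. Then there is a $\delta>0$ such that $k$-\SUM{} and $k$-\LDT{} can be solved in $O(n^{(1/2-\delta)k})$ time for all sufficiently large $k$.
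\end{proposition}

\subsection{The Reduction}

Assume for now that $2g$ divides $k$, and place $k/g$ lists in each group. Let $N=n^k$ and $\eta=\epsilon/4$. Fix a positive rational $\beta\le g^{-4/\eta}$, which determines $\sigma$, and set
\[
m=\ceil{(\eta/2)\log_gN},\qquad Q=\ceil{N^{1/4+\eta/2}},\qquad \zeta=\frac{4\sigma^2\eta}{\ln g}.
\]
The constants $\eta$, $\beta$, $\sigma$, and $\zeta$ do not depend on $k$, and $\zeta\le\eta$. These choices give
\begin{equation}\label{eq:params}
|\mathcal{T}|=O(N^{\eta/2}),\qquad \beta^m\le N^{-2},\qquad \mu\le N^{-\zeta}.
\end{equation}

\begin{description}
\item[1.] Draw the filter and a random modulus $M$ at scale $Q$.
\item[2.] Run the algorithm of Lemma~\ref{lem:stray} with $y=k/2+\floor{\zeta k/2}$. If it finds a solution, answer ``yes'' and halt. Otherwise let $W'$ be the total weight of the strays.
\item[3.] For each $t\in\mathcal{T}$, use the $\ModCount_g$ algorithm to count the tuples in $X_1^t\times\cdots\times X_g^t$ whose value is divisible by $M$. Let $W$ be the sum of these counts.
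\item[4.] Answer ``yes'' if $W>W'$, and ``no'' otherwise.
\end{description}

The calls in Step 3 are legal because $|X_i|\le N^{1/g}$ and $M\ge N^{1/2}$.

\paragraph{Efficiency of the Algorithm.}
In Step 2 we have $|X_i||X_j|\le N^{1/3}$, and by~\eqref{eq:params},
\[
\mu n^y\le N^{1/2-\zeta/2},\qquad n^{k-y}\le nN^{1/2-\zeta/2},\qquad n^k/Q^2\le N^{1/2-\eta}.
\]
Computing the weights of the strays takes expected time $\Ot(N^{1/2-\eta}|\mathcal{T}|)=\Ot(N^{1/2-\epsilon/8})$. In Step 3, building the caps takes $\Ot(N^{1/g}|\mathcal{T}|)$ time, which is negligible. Since $M=O(N^{1/2+\eta})$, the calls take time
\[
\Ot\bigl(N^{\eta/2}\cdot N^{(1/2+\eta)(1-\epsilon)}\bigr)=\Ot\bigl(N^{1/2+3\eta/2-\epsilon/2}\bigr)=\Ot\bigl(N^{1/2-\epsilon/8}\bigr).
\]
As $\zeta/2\le\epsilon/8$, the total is $\Ot(nN^{1/2-\zeta/2})$.

For general $k$, add fewer than $2g$ lists equal to $\{0\}$ to make the number of lists divisible by $2g$. The running time is then $\Ot(n^{(1/2-\zeta/2)k+g+1})$. This is $O(n^{(1/2-\delta)k})$ for $\delta=\zeta/4$ and all large $k$. For large $k$ it also dominates the cost of Lemma~\ref{lem:real}, so the same bound applies to $k$-\LDT.

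\paragraph{Correctness of the Algorithm.}
A tuple whose value is divisible by $M$ is counted in Step 3 once for each product of caps that contains it. So $W$ is the total weight of all such tuples, and $W-W'$ is the total weight of those with no close pair. It follows that $W>W'$ exactly when some tuple passes the filter and has a value divisible by $M$.

If there is a solution, fix one. By Lemma~\ref{lem:filter}(ii) it passes with probability $1-o(1)$, and then the algorithm answers ``yes'' in Step 2 or Step 4. If there is no solution, Step 2 cannot answer ``yes.'' By Lemma~\ref{lem:filter}(iii) and~\eqref{eq:params}, the probability that any tuple passes is then at most $N\beta^m\le1/N$. This proves Proposition~\ref{prop:main}.

\subsection{Three Sets in a Small Universe}

\begin{proof}[Proof of Theorem~\ref{thm:fft}]
We may assume $\epsilon\le1/2$. Given an instance of $\ModCount_6$, merge the six lists in pairs and negate the third merged list. This gives three multisets in $\{0,\ldots,M-1\}$, each of size at most $M^{2/3}$, in which we must count the triples with $a+b\equiv c\pmod M$. Writing the multiplicities in binary expresses this count as a weighted sum of $O(\log^3M)$ counts for ordinary sets. For each of those, count the triples with $a+b=c$ and those with $a+b=c+M$, using two calls to \CountSUM{} with $U=2M$. The time is $\Ot(M^{1-\epsilon})=O(M^{1-\epsilon/2})$. Apply Proposition~\ref{prop:main}.
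\end{proof}

\subsection{Counting Inner Products}

\begin{proof}[Proof of Theorem~\ref{thm:ip}]
We may assume $\epsilon\le1/2$. Fix an integer $g>\max\{8/\epsilon,4/\gamma\}$ and consider an instance of $\ModCount_g$ with lists $B_1,\ldots,B_g$. For $u\in\Z_{M_1}$ and $w\in\Z_{M_2}$ define the vectors
\[
Y_j(u)=\bigl(e^{2\pi ibu/M_1}\bigr)_{b\in B_j},\qquad Z_j(w)=\bigl(e^{2\pi ibw/M_2}\bigr)_{b\in B_j}.
\]
By orthogonality of characters, the desired count is
\[
\frac1M\sum_{u,w}\ \prod_{j=1}^gY_j(u)\cdot Z_j(w),
\]
where the dot denotes the bilinear inner product. The count is an integer, so it is enough to use $O(\log M)$-bit approximations of the entries and round the result. After scaling, the entries are Gaussian integers.

Split each factor into its real and imaginary parts and expand the product. Then apply the polarization identity
\[
g!\,z_1\cdots z_g=\sum_{I\subseteq\{1,\ldots,g\}}(-1)^{g-|I|}\Bigl(\sum_{j\in I}z_j\Bigr)^g.
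\]
A sum of inner products is a single inner product of concatenated vectors. So it suffices to evaluate $O(1)$ sums of the form $\sum_{u,w}\ip{Y(u)}{Z(w)}^g$, where the vectors have $O(M^{2/g})$ integer entries of $O(\log M)$ bits.

Such a sum has magnitude $M^{O(1)}$, and is therefore determined by its residues modulo the primes $\ell=O(\log M)$. For each $\ell$, reduce the entries to $\{0,\ldots,\ell-1\}$. Replace an entry $a$ of $Y(u)$ by the $\ell\times\ell$ zero-one array whose first $a$ rows are ones. Replace an entry $b$ of $Z(w)$ by the array whose first $b$ columns are ones. These two arrays have inner product $ab$.

We now have two lists of at most $M_2=\Theta(\sqrt M)$ binary vectors. Their dimension is $D=\Ot(M^{2/g})$, which is at most $M_2^\gamma$ for large $M$. With $D+1$ calls to \CountIP{} we learn how many pairs attain each inner product, and this gives the sum modulo $\ell$. The total time is $\Ot(M^{2/g}M^{1-\epsilon/2})=O(M^{1-\epsilon/4})$. Apply Proposition~\ref{prop:main}.
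\end{proof}

\section{Counting Faster than the Fourier Transform}\label{sec:arc}

In this section we prove Theorem~\ref{thm:arc}. Let $\Lambda=10^{61}$. Apply Lemma~\ref{lem:rigid} with this $\Lambda$ and $\gamma=1/30$ to obtain a constant $r\ge\Lambda$ and a decomposition $F_r=L+S$. Factor $L=VP$, where $V$ is $r\times s$, $P$ is $s\times r$, and $s\le r/\Lambda$. Define a trilinear form $T$ by
\[
T(x,y,z)=\sum_{\xi\in\Z_r^3}\bigl((V\otimes I\otimes I)x\bigr)_\xi\,\bigl((I\otimes V\otimes I)y\bigr)_\xi\,\bigl((I\otimes I\otimes V)z\bigr)_\xi,
\]
where $I$ is the $r\times r$ identity matrix. The definition shows that $T$ has rank at most $r^3$. Each of its three arguments has dimension $sr^2\le r^3/\Lambda$. So the asymptotic rank conjecture implies
\begin{equation}\label{eq:arc}
\AR(T)\le r^3/\Lambda,
\end{equation}
and this is our only use of the conjecture.

\subsection{From Integers to Digit Vectors}

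Let $q=\floor{r/2}$ and $m=\ceil{\log_qU}$, and write each input number with $m$ digits in base $q$. We have $a+b=c$ exactly when there are carries $\kappa_1,\ldots,\kappa_{m-1}\in\{0,1\}$ such that, with $\kappa_0=\kappa_m=0$,
\[
a_j+b_j+\kappa_j-c_j-q\kappa_{j+1}=0\qquad(0\le j<m).
\]
The carries are unique if they exist. The left side has magnitude less than $2q\le r$, so it vanishes if and only if it vanishes modulo $r$.

Enumerate the carry vectors, and for each one negate and translate the digit vectors of $C$. We obtain at most $2^m$ instances of the following problem: given $A,B,C\subseteq\Z_r^m$, each of size at most $U^{2/3}\le r^{2m/3}$, count the triples with $a+b+c=0$. We shall solve each instance in $\Ot(8^mr^m100^{-m})$ time. Since $r^m\le(3q)^m=O(3^mU)$, the total time will be
\[
\Ot\bigl(U\cdot(48/100)^m\bigr)=O(U2^{-m})=O\bigl(U^{1-1/\log_2q}\bigr),
\]
as the theorem requires.

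\subsection{Splitting the Transform}

Let $\hat A=F_r^{\otimes m}\mathbf{1}_A$, and define $\hat B$ and $\hat C$ similarly. The number of triples is
\begin{equation}\label{eq:parseval}
r^{-m}\sum_{\xi\in\Z_r^m}\hat A(\xi)\hat B(\xi)\hat C(\xi).
\end{equation}
For a set $H$ of coordinates, let $A_H$ be the result of applying $L$ to $\mathbf{1}_A$ in the coordinates of $H$, and $S$ in all the others. Then $\hat A=\sum_HA_H$. Put $d=\floor{m/30}$, which we may assume is positive, and write
\[
\hat A=A_*+\sum_{|H|\ge3d}A_H,\qquad\text{where}\quad A_*=\sum_{|H|<3d}A_H.
\]
We call $A_*$ the \emph{sparse part} and the other summands the \emph{compressible parts}. There are at most $2^m$ parts in all.

If $|H|<3d$, each element of $A$ contributes to at most $r^{3d}r^{m/30}\le r^{4m/30}$ entries of $A_H$. Hence $A_*$ has at most $2^mr^{2m/3+4m/30}=2^mr^{4m/5}$ nonzero entries. They can be computed and stored in a search tree in $\Ot(2^mr^{4m/5})$ time.

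If $|H|\ge3d$, take any $J\subseteq H$ with $|J|=d$. Let $A_{H,J}$ be defined like $A_H$, but with $P$ in place of $L$ in the coordinates of $J$. This array has $s^dr^{m-d}\le r^m\Lambda^{-d}$ entries. To compute it, first apply $P$ in the coordinates of $J$, one element of $A$ at a time, and then handle the other coordinates by Yates's algorithm. This takes $\Ot(|A|s^d+r^m\Lambda^{-d})$ time. Applying $V$ to $A_{H,J}$ in the coordinates of $J$ gives $A_H$. We never do this in full, but any single entry of $A_H$ can be recovered in $\Ot(s^d)$ time, and $s^d\le r^{m/30}$.

\subsection{The Algorithm}

Substitute these decompositions of $\hat A$, $\hat B$, and $\hat C$ into~\eqref{eq:parseval}. This gives at most $8^m$ \emph{terms}, each the sum over $\xi$ of a product of three parts. Evaluate each term as follows and add the results.

\begin{description}
\item[1.] If one of the three parts is sparse, sum over its nonzero entries. Obtain each needed entry of the other two parts from a search tree or from a compressed array.
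\item[2.] Otherwise the parts are $A_H$, $B_{H'}$, and $C_{H''}$, where all three sets have size at least $3d$.
\item[2.1.] Choose disjoint sets $J\subseteq H$, $J'\subseteq H'$, and $J''\subseteq H''$, each of size $d$. Compute $A_{H,J}$, $B_{H',J'}$, and $C_{H'',J''}$.
\item[2.2.] For each assignment to the $m-3d$ coordinates outside $J\cup J'\cup J''$, evaluate $T^{\otimes d}$ on the corresponding slices of the three arrays, using Lemma~\ref{lem:yates}. Add these values.
\end{description}

\paragraph{Efficiency of the Algorithm.}
We claim that each term costs $\Ot(r^m100^{-m})$. Because $r^{1/6}>10^{10}$ and $\Lambda/2>100^{30}$, we have
\[
2^mr^{5m/6}\le r^m100^{-m}\qquad\text{and}\qquad(2/\Lambda)^d=O(100^{-m}).
\]
These bounds cover the construction of the sparse parts and the compressed arrays. The summation in Step 1 takes time $\Ot(2^mr^{4m/5}r^{m/30})=\Ot(2^mr^{5m/6})$. By~\eqref{eq:arc} and Lemma~\ref{lem:yates}, Step 2.2 uses
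\[
O\bigl(r^{m-3d}(2r^3/\Lambda)^d\bigr)=O\bigl(r^m(2/\Lambda)^d\bigr)
\]
operations. This proves the claim.

All constants come from a fixed finite subset of a number field and can be built into the program. Each number computed is a sum of $2^{O(m)}$ products of $O(m)$ of these constants. So it has an exact representation with $O(m)$ bits, and each operation takes $\Ot(1)$ time.

\paragraph{Correctness of the Algorithm.}
Only Step 2.2 needs an explanation. Arrange the coordinates of $J\cup J'\cup J''$ into $d$ triples, each containing one coordinate of $J$, $J'$, and $J''$, in that order. On every triple, the three parts are obtained from their compressed arrays by applying $V\otimes I\otimes I$, $I\otimes V\otimes I$, and $I\otimes I\otimes V$, respectively. Multiplying the parts and summing over these $3d$ coordinates is therefore the same as evaluating $T^{\otimes d}$.

This proves the first statement of Theorem~\ref{thm:arc}. The second follows from Theorem~\ref{thm:fft}.

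\begin{remark}\label{rem:weak}
We could have applied Lemma~\ref{lem:rigid} with any $\Lambda'\ge\Lambda$ and still required only~\eqref{eq:arc}. So the weak $k$-\SUM{} conjecture already fails if there is a constant $\Lambda'$ such that every tensor of rank at most $\rho$, with all dimensions at most $\rho/\Lambda'$, has asymptotic rank at most $\rho/10^{61}$. We do not know whether our tensor $T$ can be replaced by a tight one.
\end{remark}

\section{Linear Degeneracy Testing for Odd $k$}\label{sec:odd}

When $k=2h+1$, the smaller half of the lists has only $n^h$ choices, and we can afford a separate count for each of them. A much weaker filter then suffices.

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Let $h\ge2$ and $g=6$, so that $|\mathcal{T}|=5^m$. Distribute $h+1$ lists as evenly as possible among groups $1,2,3$, and the other $h$ lists as evenly as possible among groups $4,5,6$. Any two groups together contain at most $h$ lists. For $h\ge4$ this follows from $2\ceil{(h+1)/3}\le h$, and for $h=2,3$ it can be checked directly. Call $(x_1,x_2,x_3)$ the \emph{left half} of a tuple and $(x_4,x_5,x_6)$ its \emph{right half}. Set
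\[
m=\floor{\log_{60}n},\qquad\beta=1/7,\qquad Q=\bigl\lceil\sqrt{n^{h+1}/6^m}\,\bigr\rceil,
\]
so that $\sigma=210^{-2}$. Draw the filter and a random modulus $M$ at scale $Q$. Run the algorithm of Lemma~\ref{lem:stray} with $y=h+1$, and answer ``yes'' if it finds a solution.

Otherwise, for each right half $z$ and each $j\in\{0,2\}$, we compute
\[
W_j(z)=\sum_x\wt(x)\val(x)^j,
\]
where $x$ ranges over the tuples that have right half $z$, have value divisible by $M$, and contain no close pair. (Here $0^0=1$.) We answer ``yes'' if some $z$ has $W_0(z)>0$ and $W_2(z)=0$, and ``no'' otherwise.

To compute these sums, first ignore the condition on close pairs. Fix $t\in\mathcal{T}$. For each residue modulo $M$, consider the left halves in $X_1^t\times X_2^t\times X_3^t$ whose value has that residue. We need their number, the sum of their values, and the sum of the squares of their values. After expanding the square, these three tables are given by $O(1)$ cyclic convolutions of length $M$ with $O(\log n)$-bit entries. The contribution of $t$ to $W_j(z)$, for each $z\in X_4^t\times X_5^t\times X_6^t$, is then read from the tables in $\Ot(1)$ time. Add these contributions over all $t$, and subtract the contributions of the strays.

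If $W_0(z)>0$ and $W_2(z)=0$, some tuple of positive weight has value zero. So the answer ``yes'' is always correct. Conversely, fix a solution, with right half $z$. It passes with probability $1-o(1)$. The filter and the modulus are independent. By Lemmas~\ref{lem:mod} and~\ref{lem:filter}(iii), the expected number of non-solutions with right half $z$ that pass and have a value divisible by $M$ is therefore
\[
\Ot\bigl(n^{h+1}\beta^m/Q^2\bigr)=\Ot\bigl((6/7)^m\bigr)=o(1).
\]
So with probability $1-o(1)$ the algorithm answers ``yes.''

Building and reading the tables takes $\Ot(5^m(M+n^h))$ time. Listing the strays takes expected time $\Ot(\mu n^{h+1}+6^mn^h)$, and weighing them takes $\Ot(30^mn^h)$. Since $60^m\le n$, the total is
\[
\Ot\bigl(n^{h+1}\bigl((5/6)^m+2^{-m}+\mu\bigr)\bigr).
\]
The largest of the three terms is $\mu=O(n^{-8\sigma^2/\ln60})$, and $8\sigma^2/\ln60>10^{-9}$. This proves the bound for $k$-\SUM. By Lemma~\ref{lem:real} it extends to $k$-\LDT{} whenever $h\ge c_0$.
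\end{proof}

\section{Conclusion}\label{sec:conclusion}

The exponent $3/2$ appeared in~\cite{GP18} as the depth of a decision tree and as the point at which \Patrascu's reductions lose their force. Theorem~\ref{thm:fft} gives it a third role. It is the exponent of a counting problem for which we already have a matching algorithm, and on whose exact complexity the remaining $k$-\SUM{} conjecture depends.

The main open problem is to remove the assumption from Theorem~\ref{thm:arc}. By Remark~\ref{rem:weak}, a large enough constant-factor saving in the asymptotic rank of a single tensor would do. Alternatively, one could attack \CountSUM{} or \CountIP{} directly.

Two limitations of our reduction also deserve study. First, it needs exact counts, and we do not know whether a faster \emph{decision} algorithm in a universe of size $n^{3/2}$ would have any consequence for $k$-\SUM. Second, it needs $k$ to be large, because the saving from close pairs must be enough to move whole lists from one side of meet-in-the-middle to the other. Does beating the fast Fourier transform yield a truly subquadratic algorithm for $4$-\SUM?

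\appendix

\section{Non-Rigidity of Fourier Matrices}\label{app:rigid}

We prove Lemma~\ref{lem:rigid} by interpolating a polynomial on a window of typical values, which is the method of Alman and Williams~\cite{AW17}.

Let $r=p_1\cdots p_j$ be the product of the first $j$ primes, where $j$ is large. By the Chinese remainder theorem, $F_r$ is equal to $F=F_{p_1}\otimes\cdots\otimes F_{p_j}$ up to permutations of its rows and columns. These affect neither rank nor column sparsity, so it suffices to decompose $F$.

The fourth power of $F_{p_a}/\sqrt{p_a}$ is the identity. This matrix therefore has a basis of eigenvectors with eigenvalues $i^x$, where $i=\sqrt{-1}$ and $x\in\{0,1,2,3\}$. Let $K_a$ be the matrix that multiplies each such eigenvector by its label $x$. It is a polynomial in $F_{p_a}$ with algebraic coefficients. Define
\[
K=\sum_{a=1}^j I\otimes\cdots\otimes K_a\otimes\cdots\otimes I.
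\]
The Kronecker products of the eigenvectors form a basis of $\mathbb{C}^r$. If such a product has labels $x_1,\ldots,x_j$ with sum $x$, then $K$ multiplies it by $x$ and $F$ multiplies it by $\sqrt r\,i^x$.

For a uniformly random basis vector the labels are independent. Let $\bar x$ be the mean of their sum, and let $w=\ceil{j^{2/3}}$. By Lemma~\ref{lem:hoeffding}, applied to both tails, all but a $2\exp(-2w^2/(9j))$ fraction of the basis vectors have $|x-\bar x|\le w$. Choose a polynomial $f$ of degree at most $2w$, with algebraic coefficients, such that $f(x)=\sqrt r\,i^x$ for every integer $x$ in this window. Put $S=f(K)$ and $L=F-S$.

The matrix $L$ annihilates every basis vector in the window, so its rank is at most $2r\exp(-2j^{1/3}/9)$. The matrix $S$ is a linear combination of Kronecker products, each of which is the identity in all but at most $2w$ factors. So an entry of $S$ can be nonzero only if its row and column indices differ in at most $2w$ coordinates. Each column therefore has at most $(1+jp_j)^{2w}=2^{O(j^{2/3}\log j)}$ nonzero entries. Since $r\ge2^j$, all the requirements of the lemma are met when $j$ is large enough. \qed

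\end{document}
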